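\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\KA}{K_{\Ai}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{On soft edge universality under purely local conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the unitary ensemble generated by a fixed measure $\mu$ with a determinate moment problem. Suppose that on one side of a point $\xi$, finite or infinite, $\mu$ has a density asymptotic to $e^{-Q}$, where $Q''$ is positive and varies by a bounded factor over distances large compared with $(Q'')^{-1/2}$. Elsewhere $\mu$ is arbitrary. We prove that the rescaled Christoffel--Darboux kernel converges to the Airy kernel, and that the last eigenvalue before $\xi$ has Tracy--Widom fluctuations. Purely local criteria were previously available for the sine and Bessel kernels. The result covers essential zeros at endpoints, at gap edges and inside the support, as well as Freud and Erd\H{o}s tails. On the half line it extends to tails as heavy as $\exp(-(\log x)^p)$, $p>2$.
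\end{abstract}

\section{Introduction}
Let $\mu$ be a positive measure on $\R$ with finite moments and orthonormal polynomials $p_0,p_1,\dots$. The eigenvalues of the associated unitary ensemble have joint law proportional to $\prod_{i<j}(x_i-x_j)^2\,d\mu(x_1)\cdots d\mu(x_n)$. They form a determinantal process with kernel
\[
K_n(z,z')=\sum_{j=0}^{n-1}p_j(z)p_j(z').
\]
In this paper we derive the Airy limit of $K_n$ (Theorem~\ref{t:kernel}) from information about $\mu$ on a single interval $I=(\eta,\xi)$, where $-\infty<\eta<\xi\le\infty$ and $\eta$ may be as close to $\xi$ as we like. We suppose that
\begin{equation}\label{weight}
d\mu(x)=h(x)e^{-Q(x)}dx\ \text{ on } I,\qquad Q\in C^2(I),\qquad \lim_{x\uparrow\xi}h(x)=1,
\end{equation}
with $h>0$ measurable. We work in either of two settings:
\begin{itemize}
\item[(A)] the moment problem of $\mu$ is determinate, and we put $\varphi(x)=1$;
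\item[(B)] $\xi=\infty$ and $\supp\mu\subset[0,\infty)$, and we put $\varphi(x)=x$.
\end{itemize}
Set $k=(\varphi Q')'/\varphi$, so that $k=Q''$ in setting (A). The local hypothesis is the following.
\begin{itemize}
\item[(G)] We have $k>0$ on $I$, and there is a constant $C_0$ such that, for each $L>0$ and all $x\in I$ close enough to $\xi$,
\[
|t-x|\le L\,k(x)^{-1/2}\quad\Longrightarrow\quad t\in I\ \text{ and }\ C_0^{-1}\le k(t)/k(x)\le C_0 .
\]
\end{itemize}
For (G) it suffices that $(k^{-1/2})'\to0$ at $\xi$ and, when $\xi$ is finite, that $k\to\infty$. With $k=Q''$ and $k(t)/k(x)\to1$, this is the condition in the definition of densities with Gaussian tails \cite{BKR}. If \eqref{weight} and (G) hold in setting (A) or (B), we call $\xi$ an \emph{admissible edge}. Left edges are defined by reflection.

\paragraph{Main results.} We write
\[
\KA(u,u')=\frac{\Ai(u)\Ai'(u')-\Ai'(u)\Ai(u')}{u-u'},\qquad F_2(s)=\det\big(1-\KA|_{L^2(s,\infty)}\big)
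\]
for the Airy kernel and the Tracy--Widom distribution \cite{TW}. The position of the last eigenvalue depends on all of $\mu$, so the centering and the scale have to be intrinsic. We define $a_n\in I$ and $b_n>0$ by
\begin{equation}\label{anbn}
\int_{(a_n,\xi)}K_n(x,x)\,d\mu(x)=\int_0^\infty\KA(u,u)\,du,\qquad b_n=\frac{\KA(0,0)}{K_n(a_n,a_n)e^{-Q(a_n)}} .
\end{equation}

\begin{theorem}[Airy kernel]\label{t:kernel}
Let $\xi$ be an admissible edge of $\mu$. Then $a_n$ is well defined for large $n$, $a_n\to\xi$, and $b_n^2k(a_n)\to0$. With $x=a_n+b_nu$ and $x'=a_n+b_nu'$,
\[
\lim_{n\to\infty}b_n\,e^{-(Q(x)+Q(x'))/2}K_n(x,x')=\KA(u,u'),
\]
uniformly for $(u,u')$ in compact subsets of $\R^2$.
\end{theorem}

\begin{theorem}[Extreme eigenvalue]\label{t:tw}
Let $\xi$ be an admissible edge of $\mu$, and let $\lambda_n$ be the largest eigenvalue in $(-\infty,\xi)$, with $\lambda_n=-\infty$ if there is none. Then for every $s\in\R$
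\[
\lim_{n\to\infty}\mathbb P\Big(\frac{\lambda_n-a_n}{b_n}\le s\Big)=F_2(s).
\]
The normalized extreme eigenvalues at finitely many admissible right or left edges with disjoint intervals $I$ are asymptotically independent.
\end{theorem}

At a finite endpoint of the support the scale can be computed from $a_n$ and local data.

\begin{theorem}[Scale at an essential zero]\label{t:scale}
Assume \eqref{weight} and (A), with $\xi<\infty$ and $\supp\mu\subset(-\infty,\xi]$. Suppose that as $t\downarrow0$ the function $Q''(\xi-t)$ is positive and regularly varying of index $-2-\gamma$, $\gamma\ge0$, and that $t^2Q''(\xi-t)\to\infty$. Then $\xi$ is admissible and, with $d_n=\xi-a_n$,
\[
b_n\sim d_n\Big(\frac{\Gamma(\gamma+\frac32)}{\sqrt\pi\,\Gamma(\gamma+1)}\;d_nQ'(a_n)\Big)^{-2/3}.
\]
\end{theorem}

\begin{remark}
In setting (A), with $t=\xi-x$, condition (G) holds for $Q=ct^{-\gamma}$ ($c,\gamma>0$), for $Q=e^{1/t}$ and for $Q=|\log t|^p$ ($p>1$). The Pollaczek weights correspond to $\gamma=\frac12$. Nothing is assumed to the right of $\xi$, so gap edges and interior zeros are included. At $\xi=\infty$ one may take $Q=x^\gamma$ ($\gamma>1$), $x\log x$ or $e^x$. More generally, (G) holds whenever $Q\to\infty$ and $Q''\asymp Q'^2/Q$ with $Q'>0$, the standard regularity condition for Freud and Erd\H{o}s weights \cite{LLbook}. Indeed $Q/Q'$ is then Lipschitz, so $Q$ and $Q''$ vary by bounded factors over a small multiple of this length. In setting (B) one may take $Q=x^\gamma$ for any $\gamma>0$, or $Q=(\log x)^p$ for $p>2$. Here the moment problem may be indeterminate.
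\end{remark}

\paragraph{History of the problem.} The Airy limit was found for the Gaussian and Laguerre ensembles in \cite{Forrester,TW}. Riemann--Hilbert analysis then gave Airy asymptotics for polynomial $Q$ \cite{DKMVZ,DG}, for $Q=|x|^\gamma$ \cite{KM}, for Laguerre-type weights \cite{Vanlessen} and for the Pollaczek weights \cite{ZZ}. For varying weights $e^{-nV}$, analyticity of $V$ was relaxed to finite smoothness in \cite{MM,BEY}. All of these results make assumptions on the whole weight. Levin and Lubinsky \cite{LL} showed, under hypotheses on the equilibrium measures, that the Airy limit follows from its validity on the diagonal. Bourgade and Huang \cite{BH} recently characterized the Airy process by its microscopic loop equations, which must then be verified for the model at hand.

It is also known that a hard edge becomes soft when the weight vanishes there to high order. This happens for the Laguerre weight as its exponent $\alpha$ grows \cite{BF,DMT,LVX}, and for the weight $x^\alpha e^{-x-t/x}$ \cite{XDZ}. In Theorem~\ref{t:scale} the role of $\alpha$ is played by $d_nQ'(a_n)$. For $\gamma=0$ the scale reads $d_n(2/\alpha)^{2/3}$, as in \cite[Theorem~1.1]{DMT}.

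The theory of the other two classical kernels is much more complete; see the survey \cite{Lub16}. Lubinsky \cite{Lub09} obtained the sine kernel from a local condition together with global regularity in the sense of Stahl and Totik. Eichinger, Luki\'c and Simanek \cite{ELS} removed the regularity assumption. The work closest to ours is that of Eichinger, Luki\'c and Woracek \cite{ELW}. For determinate measures they show that the sine, Bessel and confluent hypergeometric limits at $\xi$, with regularly varying scaling, are equivalent to regular variation of the mass near $\xi$. See \cite{EKLY} for self-similar measures. These results rescale about the fixed point $\xi$ and concern measures of power type. They do not reach a soft edge, whose center moves with $n$ and stays far from $\xi$ on the microscopic scale. To our knowledge, Theorem~\ref{t:kernel} is the first criterion for the Airy kernel whose only global hypothesis is determinacy.

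\begin{remark}
Let $\mu$ be determinate with $\mu([\xi,\xi+\delta))=0$, and let its density at $\xi-t$ be a logarithmico-exponential function $\omega(t)$ in the sense of Hardy. Then $\alpha(t)=t\omega'(t)/\omega(t)$ is eventually monotone as $t\downarrow0$. If its limit lies in $(-1,\infty)$, the edge is of Bessel type by \cite{ELW}. If the limit is $\infty$, then $t^2k=\alpha-t\alpha'\to\infty$. Hence $(k^{-1/2})'$, which has a limit, tends to $0$, and Theorem~\ref{t:kernel} applies. So within this class, (G) takes over exactly where the Bessel regime ends.

Determinacy cannot be dropped at a finite $\xi$. Without it $K_n$ converges locally uniformly \cite{Akh}, and the mean number of eigenvalues in $I$ stays bounded.
\end{remark}

Our proof uses the Riemann--Hilbert matrix of Fokas, Its and Kitaev \cite{FIK}. Since no global parametrix is available, we rely on inequalities for this matrix that hold for every measure. Its jump on $I$ yields a local form of the classical loop equation (see \cite{Joh,PS}), in which the rest of $\mu$ contributes only a bounded analytic function. Convexity then locates the edge and forces it to be of square-root type. Finally we take a normal limit, in the spirit of \cite{Lub08}. The limit has a constant jump, so by a classical argument it solves a differential equation, and our inequalities leave only Airy's equation.

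Section~\ref{sec:general} contains the general inequalities. Section~\ref{sec:stieltjes} establishes the square-root behavior of the Stieltjes transform. In Section~\ref{sec:extreme} we identify the limit kernel and prove the three theorems. Two lemmas on zeros are proved in Appendix~\ref{app:zeros}, and the constant in Theorem~\ref{t:scale} is computed in Appendix~\ref{app:scale}. Throughout, $y$ is the imaginary part of the complex variable in use, and $C$ denotes constants independent of $n$.

\section{The orthogonal polynomials and the unitary ensemble}\label{sec:general}

\subsection{The correlation kernel}
The facts in this subsection are classical \cite{Akh,Deift,Szego}. Write $K=K_n$, let $l_j>0$ be the leading coefficient of $p_j$, and put $[X,X']=X_1X_2'-X_2X_1'$ for $X,X'\in\C^2$. The Christoffel--Darboux formula reads
\begin{equation}\label{CD}
(z-z')K(z,z')=[\Phi(z),\Phi(z')],\qquad \Phi=\big(p_n,\ (l_{n-1}/l_n)p_{n-1}\big)^{\top}.
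\end{equation}
The zeros $x_1,\dots,x_n$ of $p_n$ are simple and lie in the interior of the convex hull of $\supp\mu$. The polynomials $p_n(x)/(x-x_j)$ are mutually orthogonal, so
\begin{equation}\label{lagrange}
K(x,x)=\sum_{j=1}^nc_j\Big(\frac{p_n(x)}{x-x_j}\Big)^2,\qquad c_j>0.
\end{equation}
We also have
\begin{equation}\label{extremal}
K(z,\bar z)=\max_{\deg P<n}\frac{|P(z)|^2}{\int|P|^2d\mu},
\end{equation}
and $\mu$ is determinate if and only if $K_n(i,-i)\to\infty$. The probability that a Borel set $E$ contains no eigenvalue is $\det(1-K|_{L^2(E,\mu)})$.

\subsection{The Riemann--Hilbert matrix}
Let $\Pi$ be the orthogonal projection in $L^2(\mu)$ onto the polynomials of degree less than $n$, and let $r_z(t)=1/(z-t)$. For nonreal $z,z'$ define
\[
\Psi(z)=\int\frac{\Phi(t)\,d\mu(t)}{z-t},\qquad S(z)=\int\frac{K(t,t)\,d\mu(t)}{z-t},\qquad D(z,z')=\int(1-\Pi)r_z\cdot(1-\Pi)r_{z'}\,d\mu .
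\]
Up to constant factors, $(\Phi,\Psi)$ is the matrix of \cite{FIK}. Put $q(X)=[X,\bar X]/2i=\imag(X_1\bar X_2)$. Both $[\cdot,\cdot]$ and $q$ are invariant under $SL_2(\R)$.

\begin{lemma}\label{l:ident}
For nonreal $z$ we have $[\Phi,\Psi]=1$, $\ q(\Phi)=yK(z,\bar z)$, $\ q(\Psi)=-yD(z,\bar z)$, and
\begin{equation}\label{ode}
\Phi'=S\Phi-K(z,z)\Psi,\qquad \Psi'=-D(z,z)\Phi-S\Psi .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{CD}, $[\Phi,\Psi]=\int K(z,t)d\mu(t)=1$, $[\Phi',\Phi]=K(z,z)$ and $q(\Phi)=yK(z,\bar z)$. Differentiating \eqref{CD} in $z$ gives
\[
[\Phi',\Psi]=\int\frac{K(z,t)}{z-t}\,d\mu(t)+\partial_z\int K(z,t)\,d\mu(t)=S(z).
\]
Here we used that $(p_j(z)-p_j(t))/(z-t)$ is orthogonal to $p_j(t)$. Next, insert $t-t'=(z-z')-(z-t)+(z'-t')$ in
\[
[\Psi(z),\Psi(z')]=\iint(t-t')K(t,t')r_z(t)r_{z'}(t')\,d\mu(t)\,d\mu(t').
\]
The result is $(z-z')\int(\Pi r_z)r_{z'}\,d\mu+\int(r_z-r_{z'})\,d\mu=-(z-z')D(z,z')$. This gives $q(\Psi)$ and $[\Psi',\Psi]=-D(z,z)$. Also $[\Phi,\Psi']=-[\Phi',\Psi]$. Since $X=[X,\Psi]\Phi+[\Phi,X]\Psi$ for every $X$, \eqref{ode} follows.
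\end{proof}

\begin{lemma}\label{l:bounds}
For $y>0$ and every nonzero real row vector $e$,
\begin{equation}\label{b1}
|e\Psi|\le\frac{|e\Phi|}{q(\Phi)},\qquad |K(z,z)|\le\frac{q(\Phi)}{y},\qquad |D(z,z)|\le\frac1{4y\,q(\Phi)} .
\end{equation}
Consequently
\begin{equation}\label{b2}
|K(z,z)D(z,z)|\le\frac1{4y^2},\qquad \Big|\frac{e\Phi'}{e\Phi}-S\Big|\le\frac1y .
\end{equation}
\end{lemma}
\begin{proof}
As $q(\Phi)>0$, the vectors $\Phi,\bar\Phi$ are independent, and $e\Phi\ne0$. Write $\Psi=\alpha\Phi+\beta\bar\Phi$. From $[\Phi,\Psi]=1$ we get $|\beta|=1/(2q(\Phi))$. Moreover
\[
0\le yD(z,\bar z)=-q(\Psi)=(|\beta|^2-|\alpha|^2)\,q(\Phi).
\]
Hence $|\alpha|\le|\beta|$ and $yD(z,\bar z)\le1/(4q(\Phi))$. Together with $|K(z,z)|\le K(z,\bar z)$ and $|D(z,z)|\le D(z,\bar z)$ this gives \eqref{b1}. Then \eqref{b2} follows from \eqref{ode}.
\end{proof}

The product $KD$ is the variance term in the loop equation; compare the variance bounds in \cite{BD,PS}.

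Suppose that $\mu$ has density $w=e^{-Q}\in C^2$ on an open interval. There $\Psi$, $\Psi'$ and $S$ have continuous boundary values from above ($+$) and below ($-$), and $\Psi_+-\Psi_-=-2\pi i\,w\Phi$. By \eqref{ode}, $S^2+KD=-[\Phi',\Psi']$, with $K,D$ evaluated at $(z,z)$. Therefore
\begin{equation}\label{jumps}
S_+-S_-=-2\pi i\,K(x,x)w,\qquad (S^2+KD)_+-(S^2+KD)_-=-2\pi i\,Q'K(x,x)w .
\end{equation}

\subsection{Reduction to a smooth weight}
From now on $\xi$ is an admissible edge. Condition (G) persists when $\eta$ is increased, as one sees by using it with $2L$. So we may assume $\frac12\le h\le2$ on $I$. Let $\mu_0$ equal $e^{-Q}dx$ on $I$ and $\mu$ off $I$. Then $\frac12\mu_0\le\mu\le2\mu_0$, and by \eqref{extremal}
\begin{equation}\label{compareK}
\tfrac12K^{\mu_0}(z,\bar z)\le K^\mu(z,\bar z)\le2K^{\mu_0}(z,\bar z).
\end{equation}
In particular $\mu_0$ is determinate in setting (A).

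\begin{lemma}\label{l:compare}
For $y>0$ we have $|S^\mu(z)-S^{\mu_0}(z)|\le C/y$, with an absolute constant $C$.
\end{lemma}
\begin{proof}
For either measure, $yK(z,\bar z)=|p_n(z)|^2\imag(-\Phi_2/\Phi_1)$. The last factor is positive and harmonic in the upper half plane. By \eqref{compareK} and Harnack's inequality, the harmonic function $\log|p_n^\mu/p_n^{\mu_0}|$ has bounded oscillation on the disc of radius $y/2$ about $z$. Its gradient at $z$ is therefore $O(1/y)$. Now apply \eqref{b2} with $e=(1,0)$.
\end{proof}

The next lemma concerns $\mu_0$ and is proved in Appendix~\ref{app:zeros}.

\begin{lemma}\label{l:zeros}
Suppose that $(x_0-r,x_0+r)\subset I$ contains no zero of $p_n$, and put $\mathcal L=2p_n'(x_0)/p_n(x_0)-Q'(x_0)$.
\begin{itemize}
\item[(i)] If $\mathcal L\le-10/r$, then $p_n$ has at most one zero in $(x_0,\xi)$, and
\[
\int_{x_0}^\xi K(x,x)e^{-Q(x)}dx\le rK(x_0,x_0)e^{-Q(x_0)} .
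\]
\item[(ii)] If $\mathcal L\ge10/r$, then $p_n$ has at most one zero in $(\eta,x_0)$.
\end{itemize}
\end{lemma}

\subsection{Two facts from function theory}
Let $H$ be analytic on the closed disc $|z-x_0|\le R$, with $x_0$ real, and let $p\ge0$ be an integer. The maximum principle, applied to $((z-x_0)^2-R^2)^pH(z)$, shows that
\begin{equation}\label{max}
|H|\le M|y|^{-p}\ \text{ on the boundary}\quad\Longrightarrow\quad |H|\le 3^pMR^{-p}\ \text{ for }|z-x_0|\le R/2 .
\end{equation}

Let $\mathcal N$ be the class of functions analytic on $\C\setminus\R$ with $f(\bar z)=\overline{f(z)}$ and $\imag f\le0$ for $y>0$. These have the Nevanlinna representation
\[
f(z)=c_0-c_1z+\int\Big(\frac1{z-t}+\frac t{1+t^2}\Big)\varrho(dt),\qquad c_0\in\R,\quad c_1\ge0,\quad \varrho\ge0 .
\]
It implies $|f(z)|\le C|f(i)|(1+|z|^2)/|y|$ and $\varrho([x-y,x+y])\le2y|\imag f(x+iy)|$. A sequence in $\mathcal N$ that is bounded at $i$ has a subsequence converging locally uniformly to a member of $\mathcal N$, and the measures $\varrho$ then converge vaguely.

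\section{The asymptotics of the Stieltjes transform near the edge}\label{sec:stieltjes}
In this section all objects refer to $\mu_0$. We start from an arbitrary sequence of degrees $n\to\infty$ and pass to subsequences freely. The dependence on $n$ is suppressed.

\subsection{The first rescaling: the window}
\begin{lemma}\label{l:window}
Along a subsequence, the second largest zero $x_*$ of $p_n$ in $I$ tends to $\xi$, and there is a fixed $\eta'<\xi$ such that $p_n$ has at least two zeros in $(\eta,\eta')$.
\end{lemma}
\begin{proof}
The Gauss quadrature measure on the zeros of $p_n$ has the same moments as $\mu_0$ up to order $2n-1$. So a subsequence converges weakly to a measure $\mu_\infty$ with all the moments of $\mu_0$. In setting (A), $\mu_\infty=\mu_0$. In setting (B), $\mu_\infty$ lives on $[0,\infty)$, and its support is unbounded because its moments grow faster than geometrically. In both cases $I\cap\supp\mu_\infty$ accumulates at $\xi$. Every neighborhood of a point of $\supp\mu_\infty$ eventually contains a zero, and the lemma follows.
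\end{proof}

By (G) and a diagonal argument, there are lengths $\ell$ with $\ell^2k(x_*)\to\infty$ such that $[x_*-\ell,x_*+\ell]\subset I$ and $C_0^{-1}\le k/k(x_*)\le C_0$ on this interval. Since $\ell<\min(x_*-\eta,\xi-x_*)$, we have $x_*-\theta\ell\to\xi$ for each fixed $\theta\in(0,1)$.

We now make the affine change of variable that sends $x_*$ to $0$ and $x_*+\ell$ to $1$, keeping the same letters. The Jacobian is absorbed into $Q$, and $\varphi$ is normalized by $\varphi(0)=1$. Then $|\varphi'|\le1$ and $\Lambda:=k(0)\to\infty$. The window $W=(-1,1)$ has the following property.
\begin{itemize}
\item[(W)] For each compact interval $J\subset W$ and large $n$, we have $J\subset I$, the functions $\varphi$ and $k/\Lambda$ lie between positive constants on $J$, and $p_n$ has at least two zeros in $I$ to the left of $J$. Moreover $h\to1$ uniformly on $J$.
\end{itemize}
The argument below applies to any choice of $\ell$ with $|\varphi'|\le1$ and $\Lambda\to\infty$, and to any open interval $W\supset(-1,1)$ satisfying (W). We use this freedom for Theorem~\ref{t:scale}. Define
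\begin{equation}\label{fv}
c=\frac{Q'(0)}2,\qquad N=\Lambda+|\varphi(i)S(i)-c|,\qquad f=\frac{\varphi S-c}N,\qquad v=\frac{\frac12\varphi Q'-c}N .
\end{equation}
Then $N\to\infty$. Since $\varphi$ is affine and nonnegative on $\supp\mu_0$, the function $f$ belongs to $\mathcal N$, with measure $\varrho(dt)=N^{-1}\varphi(t)K(t,t)\,d\mu_0(t)$. Also
\[
|f(i)|+\Lambda/N=1,\qquad v(0)=0,\qquad v'=\varphi k/(2N).
\]
Passing to a subsequence, $f\to f_\infty\in\mathcal N$ and $\varrho\to\varrho_\infty$. Likewise $v\to v_\infty$ locally uniformly on $W$, with $v_\infty$ nondecreasing.

\subsection{The local loop equation}
Put $\varepsilon(z)=N^{-2}\varphi(z)^2K(z,z)D(z,z)$. By \eqref{b2},
\begin{equation}\label{eps}
|\varepsilon(z)|\le\frac{|\varphi(z)|^2}{4N^2y^2}.
\end{equation}

\begin{lemma}\label{l:loop}
Let $J,J'\subset W$ be compact intervals, with $J$ in the interior of $J'$. There is $\delta\in(0,1)$ such that for large $n$, $x\in J$ and nonreal $z$ with $|z-x|\le\delta$,
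\begin{equation}\label{loop}
(f(z)-v(x))^2+\varepsilon(z)=U(x)+(z-x)\Theta_x(z),\qquad \Theta_x(z)=\int_{J'}\frac{\beta_x(t)\,\varrho(dt)}{z-t}+E_x(z).
\end{equation}
Here $U$ is real and continuous on $J$, $0\le\beta_x\le C$, the function $E_x$ is analytic in the disc and real on the real axis, and $|U|+|E_x|+|E_x'|\le C$.
\end{lemma}
\begin{proof}
We have $N^2(f^2+\varepsilon)=\varphi^2(S^2+KD)-2c\varphi S+c^2$. By \eqref{jumps}, the jump of $f^2+\varepsilon$ across $J'$ is $-4\pi i\,v\,d\varrho/dx$. Hence
\[
H(z)=f(z)^2+\varepsilon(z)-2\int_{J'}\frac{v(t)\varrho(dt)}{z-t}\qquad\text{and}\qquad f_0(z)=f(z)-\int_{J'}\frac{\varrho(dt)}{z-t}
\]
continue analytically across the interior of $J'$, where they are real. Both are $O(y^{-2})$ on bounded sets, uniformly in $n$. By \eqref{max} they are bounded within distance $2\delta$ of $J$ if $\delta$ is small. With $H_x=H-2v(x)f_0+v(x)^2$ and $\beta_x(t)=2(v(t)-v(x))/(t-x)$, we get
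\[
(f(z)-v(x))^2+\varepsilon(z)=\int_{J'}\beta_x(t)\frac{t-x}{z-t}\,\varrho(dt)+H_x(z).
\]
Since $\frac{t-x}{z-t}=-1+\frac{z-x}{z-t}$, the lemma holds with
\[
U(x)=H_x(x)-\int_{J'}\beta_x\,d\varrho,\qquad E_x(z)=\frac{H_x(z)-H_x(x)}{z-x}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:limit}
The function $f_\infty$ extends continuously from the upper half plane to $W$. Put $g(x)=f_\infty(x+i0)-v_\infty(x)$. Then $U\to g^2$ uniformly on $J$. In particular, each value of $g$ is real or purely imaginary. The measure $\varrho_\infty$ has density $-\imag g/\pi$ on $W$.
\end{lemma}
\begin{proof}
Take $z=x+iy$ in \eqref{loop}. The right side is bounded because $|z-x|\le|z-t|$. So $|f(x+iy)|\le C+C/(Ny)$ and $\varrho([x-y,x+y])\le C(y+1/N)$ for $y\le\delta$. A dyadic decomposition then gives $|\Theta_x(x+iy)|\le C\log(2/y)$ for $y\ge1/N$. Therefore
\begin{equation}\label{apriori}
\big|(f(x+iy)-v(x))^2-U(x)\big|\le Cy\log\frac2y+\frac C{N^2y^2},\qquad x\in J,\quad \frac1N\le y\le\delta .
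\end{equation}
Let $n\to\infty$ and then $y\downarrow0$. We see that $U$ converges uniformly, and that $(f_\infty(x+iy)-v_\infty(x))^2$ tends uniformly to the same limit. If the square of a continuous function on a half disc has a limit at the center, then by connectedness so does the function. This gives the continuous extension. The last claim is Stieltjes inversion.
\end{proof}

\subsection{Locating the edge}
The choice of $x_*$, together with Lemma~\ref{l:zeros}, restricts the sign of $g$. We prove the following in Appendix~\ref{app:zeros}.

\begin{lemma}\label{l:sign}
The measure $\varrho_\infty$ is the vague limit of $N^{-1}\sum_j\varphi(x_j)\delta_{x_j}$. The function $g$ takes no positive value on $W$, and no negative value on $W\cap(-\infty,0)$.
\end{lemma}

Only one zero of $p_n$ lies in $(0,\xi)$. So to the right of $0$ in $W$ the measure $\varrho_\infty$ vanishes and $g$ is real. By Lemma~\ref{l:sign} and continuity,
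\begin{equation}\label{shape}
\real g=0\ \text{ on }W\cap(-\infty,0],\qquad g(0)=f_\infty(0)=0 .
\end{equation}
We now show that this edge is not degenerate.

\begin{lemma}\label{l:hopf}
We have $g^2>0$ on $(0,1)$, and $g^2<0$ at points arbitrarily close to $0$. As $y\downarrow0$,
\begin{equation}\label{hopf}
|f_\infty(iy)|\ge C^{-1}\sqrt y,\qquad 0\le\arg(-f_\infty(iy))\le\frac\pi4+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $f_\infty$ is constant. Then it vanishes, so $\Lambda/N\to1$ and $v_\infty$ is strictly increasing. This makes $g=-v_\infty$ positive on $(-1,0)$, which is impossible.

So $f_\infty$ is not constant. On any subinterval of $W$ where $\varrho_\infty$ vanishes, $f_\infty$ and $g$ are therefore real and strictly decreasing. In particular both are negative on $(0,1)$. For the same reason $g$ cannot vanish on an interval. By \eqref{shape}, $g^2<0$ on a dense subset of $(-1,0)$.

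The exponential representation \cite{AD} of the Herglotz function $-f_\infty$ is
\[
\log(-f_\infty(z))=c_2+\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\chi(t)\,dt,\qquad \chi(t)=\frac1\pi\arg(-f_\infty(t+i0))\in[0,1]\ \text{ a.e.},
\]
with $c_2$ real. On $(0,1)$ we have $\chi=0$. On $(-1,0)$ we have $\real(-f_\infty)=-v_\infty\ge0$, so $\chi\le\frac12$. At $z=iy$ the real part is therefore at least
\[
\frac12\int_{-1}^0\frac{t\,dt}{t^2+y^2}-C\ge\frac12\log y-C',
\]
and the imaginary part is at most $\pi/4+O(y)$.
\end{proof}

\subsection{The second rescaling: the microscopic variable}
Take $J=[-\frac12,\frac12]$. By Lemmas~\ref{l:limit} and \ref{l:hopf}, for large $n$ the function $U$ has a zero $a$, with $a\to0$.

\begin{proposition}\label{p:sqrt}
There is $\kappa>0$ such that $f_\infty(iy)^2\sim\kappa iy$ as $y\downarrow0$ and, along a subsequence, the following holds. Put $b=(\kappa N^2)^{-1/3}$ and
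\begin{equation}\label{T}
T(\zeta)=b\Big(S(z)-\frac{\varphi(a)Q'(a)}{2\varphi(z)}\Big),\qquad z=a+b\zeta .
\end{equation}
Then for $y=\imag\zeta>0$ and every $R>0$,
\begin{equation}\label{Tbounds}
\limsup_{n\to\infty}|T(\zeta)^2-\zeta|\le\frac1{4y^2},\qquad\quad |T(\zeta)|\le\frac{C_R}y\quad\text{for $|\zeta|\le R$ and large $n$}.
\end{equation}
\end{proposition}
\begin{proof}
Let $m(r)=\varrho(J'\cap[a-r,a+r])$. Since $U(a)=0$, \eqref{apriori} gives
\[
m(r)\le2r|\imag f(a+ir)|\le C(r^{4/3}+1/N)
\]
for $1/N\le r\le\delta$. As $m$ is nondecreasing and bounded, $m(r)\le C(r^{4/3}+1/N)$ for all $r>0$.

Let $z,z'$ lie in a cone $|z-a|\le M|\imag z|$, with $s'=|z'-a|\le s=|z-a|\le\delta$. For real $t$ we have $|z-t|\ge C_M^{-1}(|t-a|+s)$, and similarly for $z'$. An integration by parts yields
\begin{equation}\label{holder}
|\Theta_a(z)-\Theta_a(z')|\le C_M\int_0^\infty\frac{s\,dm(r)}{(r+s)(r+s')}+Cs\le C_M\Big(s^{1/3}+\frac1{Ns'}\Big).
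\end{equation}
Put $z_0=a+iN^{-2/3}$. Comparing with $a+i\delta$ shows that $\Theta_a(z_0)$ is bounded, so it converges to some $\kappa$ along a subsequence. Comparing with $\bar z_0$ shows that $\kappa$ is real. Comparing with $a+iy$ for fixed $y$, and letting $n\to\infty$ in \eqref{loop}, we obtain
\[
f_\infty(iy)^2=iy\big(\kappa+O(y^{1/3})\big).
\]
The first bound in \eqref{hopf} gives $\kappa\ne0$. If $\kappa<0$, then $\arg(-f_\infty(iy))\to3\pi/4$, contrary to the second bound. Thus $\kappa>0$.

By \eqref{holder}, $\Theta_a(a+b\zeta)\to\kappa$ for each fixed nonreal $\zeta$. We have $\varphi(z)T(\zeta)=bN(f(z)-v(a))$, so \eqref{loop} becomes
\[
\varphi(z)^2T(\zeta)^2=\zeta\,\Theta_a(z)/\kappa-b^2N^2\varepsilon(z).
\]
Since $\varphi(z)\to1$ locally uniformly in $\zeta$, the first bound in \eqref{Tbounds} follows from \eqref{eps}. The second holds because $\varphi(z)T(\zeta)$ belongs to $\mathcal N$ as a function of $\zeta$ and is bounded at $\zeta=i$.
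\end{proof}

\section{The Airy kernel and the extreme eigenvalue}\label{sec:extreme}
We keep the variable, the subsequence and the numbers $a,b$ of Section~\ref{sec:stieltjes}.

\subsection{Uniform convergence of $K_n$ at the edge}
Define
\[
G(\zeta)=\exp\Big(-\frac{Q(a)}2-\int_a^{a+b\zeta}\frac{\varphi(a)Q'(a)}{2\varphi(t)}\,dt\Big).
\]
On any fixed disc this function is analytic and zero-free for large $n$, and it is positive on the real axis. Since $(\varphi Q')'=O(N)$ on $J$ and $Nb^2\to0$,
\begin{equation}\label{flat}
e^{-Q(a+bu)}G(u)^{-2}\to1,\qquad bQ'(a+bu)+2G'(u)/G(u)\to0,
\end{equation}
locally uniformly for real $u$.

\begin{proposition}\label{p:airy}
Along a further subsequence, for each of the measures $\mu$ and $\mu_0$,
\[
b\,G(\zeta)G(\zeta')K(a+b\zeta,a+b\zeta')\to\KA(\zeta,\zeta')
\]
locally uniformly in $\C^2$. Moreover, suitable constant multiples of $G(\zeta)p_n(a+b\zeta)$ converge locally uniformly to a nontrivial real linear combination of $\Ai$ and $\Ai'$.
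\end{proposition}
\begin{proof}
Fix one of the two measures and define $T$ by \eqref{T} with its own $S$. By Lemma~\ref{l:compare} this changes $T$ by at most $C/y$, where now $y=\imag\zeta$. So the second bound in \eqref{Tbounds} persists, and
\begin{equation}\label{T2}
\limsup_n|T(\zeta)|\le|\zeta|^{1/2}+\frac Cy,\qquad \limsup_n|T(iy)^2-iy|\le Cy^{-1/2}\quad(y\ge1).
\end{equation}

\emph{Step 1: normalization.} Since $q(\Phi(a+ib))>0$, there is $E\in SL_2(\R)$ such that $E\Phi(a+ib)$ is a multiple of $(i,1)^\top$. Put
\[
\hat\Phi(\zeta)=G(\zeta)E\Phi(z),\quad \hat\Psi(\zeta)=G(\zeta)^{-1}E\Psi(z),\quad \hat K=bG^2K(z,z),\quad \hat D=bG^{-2}D(z,z).
\]
Note that $T=bS+G'/G$. Then $[\hat\Phi,\hat\Psi]=1$, and \eqref{ode}, \eqref{b1} and \eqref{b2} hold in the variable $\zeta$ for $\hat\Phi,\hat\Psi,T,\hat K,\hat D$. The ratio $\hat\Phi_1/\hat\Phi_2$ is a self-map of the upper half plane fixing $i$. The quantity $(1+|\zeta|^2)/y$ is twice the hyperbolic cosine of the hyperbolic distance from $\zeta$ to $i$. So \eqref{b1} and the Schwarz--Pick lemma give
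\begin{equation}\label{pick}
|\hat\Phi||\hat\Psi|\le\frac{|\hat\Phi|^2}{q(\hat\Phi)}\le\frac{1+|\zeta|^2}y .
\end{equation}

\emph{Step 2: compactness.} Let $\nu$ be the common modulus of the entries of $\hat\Phi(i)$, and put $A_n=\hat\Phi/\nu$ and $B_n=\nu\hat\Psi$. Each entry of $A_n$ has logarithmic derivative $O(1/y)$ on bounded sets, by \eqref{b2} and \eqref{Tbounds}. Integrate from $i$, first horizontally and then vertically, and use \eqref{pick}. For $|\zeta|\le R$ we obtain
\[
|A_n|+|A_n|^{-1}+|B_n|\le C_R|y|^{-p},
\]
with an integer $p=p(R)\ge1$. By \eqref{max} and Montel's theorem, along a subsequence $A_n$ converges to an entire function $A\not\equiv0$, real on $\R$, and $B_n$ converges off $\R$ to a function $B$.

Let $\omega(u)$ be the density of the measure at $a+bu$, divided by $G(u)^2$. By \eqref{flat} and (W), $\omega\to1$ locally uniformly. By the definition of $\Psi$ and the analyticity of $G$, the function
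\begin{equation}\label{cauchy}
\frac1{1+\nu^2}\Big(B_n(\zeta)-\nu^2\int_{-R}^R\frac{A_n(u)\omega(u)}{\zeta-u}\,du\Big)
\end{equation}
is analytic in $|\zeta|<R$. It is $O(|y|^{-p})$ there, so by \eqref{max} any limit is analytic in $|\zeta|<R/4$. If $\nu\to\infty$ along a subsequence, the Cauchy integral of $A$ has no jump near $0$, which forces $A\equiv0$. We may therefore assume that $\nu\to\nu_0\in[0,\infty)$. As $R$ is arbitrary, the restrictions of $B$ to the two half planes extend to entire functions $B_\pm$, with
\begin{equation}\label{limitjump}
B_+-B_-=-2\pi i\,\nu_0^2A,\qquad B_-(\bar\zeta)=\overline{B_+(\zeta)},\qquad [A,B_\pm]=1 .
\end{equation}

\emph{Step 3: the differential equation.} By \eqref{limitjump}, the matrix $\mathcal M=(A',B_\pm')(A,B_\pm)^{-1}$ does not depend on the sign. It is entire, traceless and real on $\R$. Off $\R$ it is the limit of the matrices $\mathcal M_n$ given by
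\[
\mathcal M_nX=[X,\hat\Psi]\hat\Phi'+[\hat\Phi,X]\hat\Psi' .
\]
From \eqref{ode}, \eqref{b1} and \eqref{pick},
\[
\|\mathcal M_n\|\le2\Big(|T|+\frac1y\Big)\frac{1+|\zeta|^2}y,\qquad -\det\mathcal M_n=T^2+\hat K\hat D .
\]
By \eqref{T2}, $\|\mathcal M\|\le CR^{7/2}y^{-2}$ on the circle $|\zeta|=R\ge1$, with $C$ independent of $R$. Then \eqref{max} gives $\|\mathcal M(\zeta)\|=O(|\zeta|^{3/2})$, and so $\mathcal M=\mathcal M_0+\zeta\mathcal M_1$. By \eqref{T2} and \eqref{b2}, the polynomial $\det\mathcal M+\zeta$ tends to zero along the positive imaginary axis. Hence $\det\mathcal M=-\zeta$.

It follows that $\mathcal M_1$ is nilpotent and nonzero. After multiplying $A$ and $B$ by a constant matrix in $SL_2(\R)$, we have
\[
\mathcal M=\begin{pmatrix}\alpha&\sigma\\ \sigma(\zeta-\alpha^2)&-\alpha\end{pmatrix},\qquad \sigma=\pm1,\quad\alpha\in\R .
\]
Thus every solution of $X'=\mathcal MX$ satisfies $X_1''=\zeta X_1$ and $X_2=\sigma(X_1'-\alpha X_1)$.

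\emph{Step 4: identification.} Write $A^1$ and $B_\pm^1$ for the first entries of $A$ and $B_\pm$. Since $K(x,x)\ge0$, for real $u$ we have
\[
0\le[A',A](u)=\sigma\big((A^1)'(u)^2-uA^1(u)^2\big).
\]
Taking $u<0$ gives $\sigma=1$. The right side has derivative $-(A^1)^2$, so $A^1$ is square integrable at $+\infty$. Hence $A^1=c_3\Ai$ with $c_3$ real and nonzero. By \eqref{CD} the rescaled kernel converges to $\nu_0^2c_3^2\KA$.

The Wronskian of $\Ai$ and $\Bi$ is $1/\pi$. So $[A,B_+]=1$ gives $B_+^1=(\pi/c_3)(\Bi+\beta\Ai)$ for some $\beta\in\C$. On the positive imaginary axis, $\Ai$ grows faster than any power. On the same ray
\[
\Bi(\zeta)-i\Ai(\zeta)=-2ie^{\pi i/3}\Ai(e^{-2\pi i/3}\zeta)
\]
decays \cite[\S\S9.2, 9.7]{DLMF}, and $A^1B_+^1=O(y)$ by \eqref{pick}. This forces $\beta=-i$. Then $B_+^1-B_-^1=-2\pi i\Ai/c_3$, and \eqref{limitjump} gives $\nu_0^2c_3^2=1$.

Finally, $Gp_n$ is a constant multiple of $e_nA_n$ for a real unit row vector $e_n$. Passing to a subsequence along which $e_n$ converges proves the last claim.
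\end{proof}

\subsection{Convergence of the trace}
\begin{proposition}\label{p:trace}
Along the same subsequence, for every $s\in\R$,
\[
\int_{(a+bs,\xi)}K^\mu(x,x)\,d\mu(x)\to\int_s^\infty\KA(u,u)\,du .
\]
\end{proposition}
\begin{proof}
Let $P$ be the combination of $\Ai$ and $\Ai'$ that Proposition~\ref{p:airy} gives for $\mu_0$. As $u\to+\infty$ we have $\Ai'/\Ai\sim-\sqrt u$. So $P$ has no large positive zeros, and $P'/P\sim-\sqrt u$. Fix a large $u_0$, and put $x_0=a+bu_0$ and $r=b$. For large $n$ there is no zero of $p_n^{\mu_0}$ within distance $r$ of $x_0$. By \eqref{flat}, the quantity $r\mathcal L$ in Lemma~\ref{l:zeros} tends to $2P'(u_0)/P(u_0)<-10$. That lemma, \eqref{compareK} and Proposition~\ref{p:airy} give
\[
\limsup_n\int_{(x_0,\xi)}K^\mu(x,x)\,d\mu(x)\le4\KA(u_0,u_0).
\]
The right side tends to $0$ as $u_0\to\infty$. On $[a+bs,x_0]$ we use Proposition~\ref{p:airy} and \eqref{flat}.
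\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{t:kernel}]
Take any sequence of degrees and extract a subsequence as above. The limit in Proposition~\ref{p:trace} is strictly decreasing in $s$. So $a_n$ exists for large $n$, it is unique, and $(a_n-a)/b\to0$. By Proposition~\ref{p:airy} and \eqref{flat}, $b_n/b\to1$, and the asserted limit holds along the subsequence. In the rescaled variable we have $a_n\to0$ and $b_n^2k(a_n)=O(Nb^2)\to0$. In the original variable this means $a_n\to\xi$ and $b_n^2k(a_n)\to0$.

The numbers \eqref{anbn} do not depend on the subsequence, so all these statements hold for the full sequence. The same argument gives
\begin{equation}\label{trace}
\lim_{n\to\infty}\int_{(a_n+b_ns,\xi)}K_n(x,x)\,d\mu(x)=\int_s^\infty\KA(u,u)\,du,\qquad s\in\R .
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tw}]
We pass from kernels to determinants as in \cite[\S4.3]{DMT}, using two results of \cite[Theorems~2.20 and 3.4]{Simon}. First, if nonnegative trace class operators converge weakly to a trace class operator and their traces converge to its trace, then they converge in trace norm. Second, the Fredholm determinant is continuous in that norm.

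The probability in question is $\det(1-\mathcal K_n)$. Here $\mathcal K_n$ is the restriction of $K_n$ to $L^2((a_n+b_ns,\xi),\mu)$, carried isometrically into $L^2(s,\infty)$ by the rescaling. We have $0\le\mathcal K_n\le1$, and the kernels converge locally uniformly by Theorem~\ref{t:kernel}. So $\mathcal K_n\to\KA$ weakly. The traces converge by \eqref{trace}, and the first assertion follows.

For several edges we obtain a block operator, and it suffices to show that its off-diagonal blocks tend weakly to zero. Let $I'$ be disjoint from $I$, and let $x=a_n+b_nu$. The reproducing property gives, for large $n$,
\[
\int_{I'}K_n(x,t)^2d\mu(t)\le K_n(x,x)-\int_{|t-a_n|\le Rb_n}K_n(x,t)^2d\mu(t).
\]
After multiplication by $b_ne^{-Q(x)}$, the right side converges locally uniformly in $u$ to $\KA(u,u)-\int_{-R}^R\KA(u,u')^2du'$. Since $\KA$ is a projection on $L^2(\R)$, this decreases to $0$ as $R\to\infty$. So the block operator converges in trace norm to a direct sum, and the limiting determinant factors.
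\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:scale}]
We use the uniform convergence theorem and Karamata's theorem for regularly varying functions \cite{BGT}. The first gives (G), since $Q''(\xi-t)^{-1/2}=o(t)$. It also shows that in Section~\ref{sec:stieltjes} we may take $\ell=\xi-x_*$ and $W=(-\infty,1)$. The second gives $Q'(\xi-t)\sim tQ''(\xi-t)/(1+\gamma)$.

Put $\alpha_*=\ell Q'(x_*)$ in the original variable, so that $c=\alpha_*/2$ in \eqref{fv} and $\Lambda\sim(1+\gamma)\alpha_*$. Along a subsequence $c/N\to\tau\in[0,\infty)$, and
\begin{equation}\label{vinf}
v_\infty(x)=\tau\big((1-x)^{-1-\gamma}-1\big),\qquad x<1 .
\end{equation}
In Appendix~\ref{app:scale} we show that
\begin{equation}\label{kappa}
\sqrt\kappa=2\tau c_\gamma,\qquad c_\gamma=\frac{\Gamma(\gamma+\frac32)}{\sqrt\pi\,\Gamma(\gamma+1)} .
\end{equation}
Thus $\tau>0$ and $N\sqrt\kappa\sim c_\gamma\alpha_*$. In the original variable, $b_n\sim\ell(c_\gamma\alpha_*)^{-2/3}$ and $a_n=x_*+o(\ell)$. So $\ell\sim d_n$ and $\alpha_*\sim d_nQ'(a_n)$. Every sequence of degrees has such a subsequence, and the theorem follows.
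\end{proof}

\appendix
\section{Estimates on the zeros}\label{app:zeros}
In this appendix the measure is $\mu_0$ and $w=e^{-Q}$.

\subsection{Proof of Lemma~\ref{l:zeros}}
We use only that $\varphi$ is affine, positive on $I$ and nonnegative on the support, and that $\varphi Q'$ increases on $I$. These properties are invariant under reflection, so it is enough to prove (i).

Let $P$ be obtained from $p_n$ by removing at most two linear factors, and put $F=P^2w$. Removing a factor raises $(\log F)'(x_0)$ by at most $2/r$, so $(\log F)'(x_0)\le-6/r$. The function $\varphi(t)/(t-x_j)$ has derivative $-\varphi(x_j)/(t-x_j)^2\le0$. Hence $\varphi\,(\log F)'$ decreases on every subinterval of $I$ that is free of zeros of $P$. Since $\varphi(x_0\pm r)\ge0$, we also have $\varphi(t)\le\varphi(x_0)(1+|t-x_0|/r)$. Therefore
\begin{equation}\label{decay}
(\log F)'(t)\le-\frac6{r+t-x_0}\qquad\text{if $t\in[x_0,\xi)$ and $P$ has no zero in $[x_0,t]$.}
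\end{equation}

Suppose that $p_n$ has two zeros in $(x_0,\xi)$, and let $t_1<t_2$ be the first two. Take $P=p_n/((t-t_1)(t-t_2))$, and put $s=t_1-x_0\ge r$. By \eqref{decay}, $F\ge F(t_1)$ on $[x_0,t_1]$, and
\[
F(t_1+u)\le F(t_1)\Big(1+\frac u{r+s}\Big)^{-6},\qquad 0\le u\le t_2-t_1 .
\]
The polynomial $p_nP=(t-t_1)(t-t_2)P^2$ is nonnegative outside $(t_1,t_2)$, so the unknown part of $\mu_0$ can be discarded:
\begin{align*}
0=\int p_nP\,d\mu_0&\ge F(t_1)(t_2-t_1)\Big(\int_0^su\,du-\int_0^\infty u\Big(1+\frac u{r+s}\Big)^{-6}du\Big)\\
&=F(t_1)(t_2-t_1)\Big(\frac{s^2}2-\frac{(r+s)^2}{20}\Big).
\end{align*}
The last expression is positive because $r\le s$. This is a contradiction.

So each polynomial $P_j=p_n/(t-x_j)$ has at most one zero $t_1$ in $(x_0,\xi)$. Write $P_j=P$ or $P_j=(t-t_1)P$, where $P$ has no zero in $[x_0,\xi)$. For $t\ge x_0$ we have $|t-t_1|/|x_0-t_1|\le1+(t-x_0)/r$. With \eqref{decay} this gives
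\[
P_j(t)^2w(t)\le P_j(x_0)^2w(x_0)\Big(1+\frac{t-x_0}r\Big)^{-4},\qquad x_0\le t<\xi .
\]
Summing with the weights in \eqref{lagrange} and integrating completes the proof.\qed

\subsection{Proof of Lemma~\ref{l:sign}}
The function $\tilde f=(\varphi p_n'/p_n-c)/N$ belongs to $\mathcal N$, with measure $N^{-1}\sum_j\varphi(x_j)\delta_{x_j}$. By \eqref{b2}, $|\tilde f-f|\le|\varphi|/(N|y|)$. So $\tilde f\to f_\infty$, which proves the first claim.

Suppose that $g(t_0)$ is real and nonzero for some $t_0\in W$. Then $g^2>0$ near $t_0$, so $\varrho_\infty$ vanishes on a neighborhood of a compact interval $J_0$ centered at $t_0$. Hence $p_n$ has $o(N)$ zeros in $J_0$. Write
\[
\tilde f=f_1+f_2,\qquad f_1(z)=\frac1N\sum_{x_j\in J_0}\frac{\varphi(x_j)}{z-x_j}.
\]
For positive weights $m_j$, Boole's identity \cite{Loomis} says that the set $\{x\in\R:|\sum m_j/(x-x_j)|>\epsilon\}$ has length $2\sum m_j/\epsilon$. Thus $f_1\to0$ in measure on $\R$. The function $f_2$ is analytic across the interior of $J_0$, is $O(1/|y|)$, and tends to $f_\infty$ off $\R$. By \eqref{max} and Vitali's theorem, $f_2\to f_\infty$ uniformly near $t_0$.

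Fix $R>0$ and let $r=R/N$. The points of $J_0$ within distance $r$ of a zero form a set of length $o(1)$. So for large $n$, any fixed neighborhood of $t_0$ contains a point $x_0$ at distance more than $r$ from all zeros, with
\[
|\tilde f(x_0)-v(x_0)-g(t_0)|\le\tfrac12|g(t_0)| .
\]
At this point $\mathcal L=2N(\tilde f(x_0)-v(x_0))/\varphi(x_0)$. It has the sign of $g(t_0)$, and $|\mathcal L|\ge10/r$ if $R$ was chosen large enough.

If $g(t_0)>0$, Lemma~\ref{l:zeros}(ii) contradicts (W). If $g(t_0)<0$ and $t_0<0$, we can take $x_0<0$. Then Lemma~\ref{l:zeros}(i) contradicts the fact that $0$ is the second largest zero in $I$.\qed

\section{The constant in Theorem~\ref{t:scale}}\label{app:scale}
We prove \eqref{kappa}. Put $s=f_\infty+\tau=\lim p_n'/(Np_n)$. All zeros of $p_n$ lie in $(-\infty,1)$, and only one is positive. So $\varrho_\infty$ is supported in $(-\infty,0]$, and $s\ge0$ on $(1,\infty)$. Since $s$ decreases on $(0,\infty)$ and $s(0)=\tau$, its Nevanlinna representation takes the form
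\[
s(z)=s(\infty)+\int\frac{\varrho_\infty(dt)}{z-t},\qquad s(\infty)\ge0,\qquad s(\infty)+\int\frac{\varrho_\infty(dt)}{|t|}=\tau .
\]
As $|t|/|z-t|\le|z|/|y|$ for real $t$, it follows that $|s(z)|\le\tau|z|/|y|$. By \eqref{shape} and \eqref{vinf}, $\real s(x+i0)=\tau(1-x)^{-1-\gamma}$ for $x<0$. The same boundary condition is satisfied by
\[
s_0(z)=\frac{\tau\sqrt z}\pi\int_0^\infty\frac{(1+t)^{-1-\gamma}}{\sqrt t\,(z+t)}\,dt=\tau-\frac{\tau\sqrt z}\pi\int_0^\infty\frac{1-(1+t)^{-1-\gamma}}{\sqrt t\,(z+t)}\,dt .
\]
Both $s$ and $s_0$ are continuous in the closed upper half plane and real on $(0,\infty)$. So $(s-s_0)/\sqrt z$ is real on $\R\setminus\{0\}$ and is $O(|z|^{-1/2})$ at $0$. By reflection it is entire. On $|z|=R\ge1$ it is $O(R^{1/2}/|y|)$, so by \eqref{max} it vanishes identically.

Thus $f_\infty=s_0-\tau$. Since $f_\infty(iy)^2\sim\kappa iy$, an integration by parts gives
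\[
\sqrt\kappa=\frac\tau\pi\int_0^\infty\frac{1-(1+t)^{-1-\gamma}}{t^{3/2}}\,dt=\frac{2\tau(1+\gamma)}\pi\int_0^\infty\frac{dt}{\sqrt t\,(1+t)^{2+\gamma}}=\frac{2\tau\,\Gamma(\gamma+\frac32)}{\sqrt\pi\,\Gamma(\gamma+1)} .
\]
This is \eqref{kappa}.\qed

\end{document}
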